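# Quantum complexity growth at the optimal rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown and Susskind conjectured that the complexity of a random quantum circuit grows linearly with its size $T$ for an exponentially long time. For circuits of independent Haar-random gates, the best known bound at constant error is $\Omega(T/\log T)$. We remove the logarithm. After an initial period of polynomial length, a random circuit on $n$ qubits has complexity $\Omega(\min\{T,4^n/n\})$, and its output state has complexity $\Omega(\min\{T,2^n/n\})$. The bounds hold for brickwork, nearest-neighbor and all-to-all circuits, at any fixed positive fidelity, against arbitrary two-qubit gates and any number of ancillas. They are optimal up to a constant factor throughout the linear regime, and for states also after saturation. The proof shows that a typical gate adds $\Omega(\log T)$ to the information that the circuit transmits through a Gaussian channel.

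## 1 Motivation and overview

A circuit with $T$ gates certifies that its output has complexity at most $T$. A lower bound has to exclude every shortcut, which is far harder. Random circuits are a model of chaotic dynamics in which shortcuts are expected to be absent.

**Conjecture** (Brown and Susskind [2]). *The complexity of a typical local random circuit is proportional to its size, up to sizes exponential in the number of qubits.*

Brandão, Chemissany, Hunter-Jones, Kueng and Preskill [1] approached the conjecture through unitary designs. They obtained polynomial growth for qubits, and linear growth when the local dimension is large in terms of $T$. Later work came close to the conjecture for qubits, but each result leaves a gap.

1. *Factors of $n$.* Spectral gaps and designs give $T/\mathrm{poly}(n)$ [5, 6, 8].
2. *A logarithm.* Li's direct argument [7] gives $\Omega(T/\log T)$. At exponential times this still loses a factor of order $n$.
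3. *The ensemble.* A tight bound is known for a specially constructed ensemble with correlated gates [9], but not for independent random gates.

We obtain the tight bound for independent gates.

**Theorem** (informal). *A typical random circuit with $\mathrm{poly}(n)\le T\le 4^n/n$ gates cannot be approximated, even with fidelity $0.01$, by fewer than $cT$ two-qubit gates. Here $c>0$ is an absolute constant.*

The logarithm comes from counting. A net for the circuits with $r$ continuous gates has $\exp(O(r\log r))$ elements, and [7] shows that a random circuit avoids any given $\exp(cT)$ balls of constant radius. We show that it avoids $\exp(cT\log T)$ such balls.

To do so, we observe the output through Gaussian noise at a signal-to-noise ratio $k\approx T\log T$ and follow the mutual information as gates are added. The argument has three steps.

- If the output is compressible, the observation reveals a constant fraction of it, at all earlier times too.
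- In that case, a random rotation of size $k^{-1/2}$ in a scrambled direction adds a constant to the information.
- Comparing nearby circuits transfers this gain to each of the $\Omega(\log k)$ scales between $k^{-1/2}$ and $k^{-2/5}$.

The information then grows by $\Omega(T\log T)$. It can never exceed $k/2$, so a suitable choice of $k$ gives a contradiction.

## 2 Quantum complexity and metric entropy

### 2.1 Definitions of complexity

Let $d=2^n$ and $\tau=\mathrm{tr}/d$. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|O\|_2^2=\tau(O^\dagger O)$. Logarithms are natural. Unless a dependence is stated, $c$ and $C$ are positive absolute constants that may change between occurrences.

We treat states and unitaries together.

| | space $\mathcal H$ | inner product $(x\vert y)$ | outputs $\mathcal X$ | dimension $D$ |
|---|---|---|---|---|
| states | $\mathbb C^d$ | $x^\dagger y$ | unit vectors | $2^n$ |
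| unitaries | $\mathbb C^{d\times d}$ | $\tau(x^\dagger y)$ | $U(d)$ | $4^n$ |

In the second row, a unitary is identified with its normalized Choi vector. Operators act on $\mathcal H$ by left multiplication. We also regard $\mathcal H$ as a real space with inner product $\langle x,y\rangle=\mathrm{Re}\,(x|y)$ and norm $|x|$.

**Definition 1** (complexity). Consider circuits of arbitrary two-qubit gates on arbitrary pairs, with any number of ancillas that start in $|0\rangle$ and are discarded at the end. Let $\rho$ be the output on input $|0^n\rangle$ in the state case, and the normalized Choi state in the unitary case. For $X\in\mathcal X$ and $F\in(0,1)$, the complexity $\mathcal C_F(X)$ is the least size of such a circuit with $(X|\rho X)\ge F$.

Approximation within trace distance or diamond distance $\delta$ implies fidelity at least $1-\delta$. Lower bounds on $\mathcal C_F$ therefore apply to those notions as well.

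### 2.2 Random circuit models

Let $U_T$ be a product of $T$ independent Haar-random gates from $U(4)$, placed in one of the following ways.

- *Brickwork.* Layers alternate between the pairs $(1,2),(3,4),\dots$ and $(2,3),(4,5),\dots$ of a line. Set $T_0=n(\log n)^5$.
- *Sequential.* Each gate acts on an independent, uniformly random edge of a fixed graph, which is either the line or the complete graph. Set $T_0=n^{140}$.

The exponents in $T_0$ are not optimized. The output $X$ is $U_T|0^n\rangle$ or $U_T$, and we put
$$T_*=\min\{T,\;D/n\}.$$

### 2.3 Complexity from entropy

**Theorem 1** (linear growth). *For every $F\in(0,1)$ there are $c_F>0$ and $n_F$ such that, in each model, for all $n\ge n_F$ and $T\ge T_0$,*
$$\Pr\big[\mathcal C_F(X)\ge c_F\,T_*\big]\ge 1-e^{-\sqrt{T_*}}.$$

This follows from a statement that does not mention competing circuits.

**Theorem 2** (metric entropy). *For every $\varepsilon\in(0,1)$ there are $c_\varepsilon>0$ and $n_\varepsilon$ such that, in each model, the following holds for all $n\ge n_\varepsilon$ and $T\ge T_0$. Every set $\mathcal V\subset\mathcal H$ of unit vectors with $\log|\mathcal V|\le c_\varepsilon T_*\log T_*$ satisfies*
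$$\Pr\Big[\max_{v\in\mathcal V}|(v|X)|\ge\varepsilon\Big]\le e^{-\sqrt{T_*}}.$$

### 2.4 Entropy production

Let $Z$ be a standard Gaussian vector in the real space $\mathcal H$. For a random $X\in\mathcal X$ independent of $Z$, define
$$Y=\sqrt k\,X+Z,\qquad I_k(X)=I(X;Y),\qquad q_k(X)=\mathbb E\,\big|\mathbb E[X\mid Y]\big|^2 .$$
The number $q_k\in[0,1]$ measures how much of $X$ can be recovered from $Y$.

We cut the circuit into pieces called cells. In the definition below, the $P_j$ generate variations of the late gates of a cell, the $B_\mu$ generate variations of a few earlier gates, and $S$ is an initial stretch that scrambles both.

**Definition 2** (cell). A random unitary $V$ is a *cell of size $L$ at level $k$* if, possibly on a larger probability space, there are random Hermitian unitaries $P_1,\dots,P_L,B_1,\dots,B_\ell$ and a random unitary $S$ with the following properties. The parameters obey $(\log k)^{3/2}\le\ell\le L$ and $p:=\ell L\le k^{1/20}$. For $a=(\mu,j)$, put $A_a=\frac12[B_\mu,P_j]$.

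- **(C1)** For every $t\in\mathbb R^L$, the unitary $Ve^{it_LP_L}\cdots e^{it_1P_1}$ has the law of $V$.
- **(C2)** For every $\mu$ and real $\alpha$, the tuple $(e^{-i\alpha B_\mu}P_je^{i\alpha B_\mu})_j$ has the law of $(P_j)_j$.
- **(C3)** The Gram matrix $\Theta_{ab}=\tau(A_a^\dagger A_b)$ obeys $\mathbb E\,\mathrm{tr}\,\Theta\ge c_0p$ and $\mathbb E\,\mathrm{tr}\,\Theta^2\le C_0p$.
- **(C4)** The tuple $(SA_aS^\dagger)_a$ is independent of $S$ and lies in a fixed unital $*$-algebra $\mathfrak A$. Every traceless $O\in\mathfrak A$ with $\|O\|\le1$ satisfies
$$\mathbb E|(\xi'|S^\dagger OS\xi)|^2\le C_0(D^{-1}+k^{-2})\quad\text{for }\xi,\xi'\in\mathrm{conv}\,\mathcal X,$$
$$\mathbb E|(\xi|S^\dagger OS\xi)|^4\le C_0k^{-2}\quad\text{for }\xi\in\mathcal X.$$

Here $c_0$ and $C_0$ are absolute constants, fixed by the constructions in Section 5.5.

Our main technical result is that a cell produces a logarithmic amount of information per gate.

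**Proposition 3.** *For every $f\in(0,1)$ there are $\gamma\in(0,1)$ and $k_f$ with the following property. Let $V$ be a cell of size $L$ at level $k$, where $k_f\le k\le\gamma D$. Let $X\in\mathcal X$ be independent of the cell, with*
$$q_{k/4}(X)\ge f,\qquad q_k(X)-q_{k/4}(X)\le\gamma .$$
*Then $I_k(VX)-I_k(X)\ge\gamma L\log k$.*

**Proposition 4.** *In each model, for large $n$ and $T\ge T_0$, the product of the last $\lfloor T_*\rfloor$ gates can be written as $V_N\cdots V_1$, with $N\le T_*$ independent factors of at most $T_*^{1/5}$ gates each. Some of the factors are cells at every level $k\in[T_*,\min\{T_*^2,D\}]$, and their sizes sum to at least $c_1T_*$ for an absolute constant $c_1>0$.*

### 2.5 Relation to previous work

The route from designs to complexity was developed in [3, 1]. Linear growth of exact complexity, up to factors of $n$, was proved in [4]. Chen, Haah, Haferkamp, Liu, Metger and Tan [5] obtained $T/\mathrm{poly}(n)$ at constant error for $T\lesssim2^{n/2}$. Baer and Haah [6] proved spectral gaps of optimal order, which extend the time range. Faster convergence to designs was shown in [8].

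The closest result is due to Li [7]. For all-to-all circuits and all $2\le T\le4^n$, Li proves unitary complexity $\Omega(T/\log T)$ by showing that $U_T$ avoids any given $e^{cT}$ balls of constant radius. Theorems 1 and 2 gain a factor $\log T$ in both exponents of this comparison, the complexity and the logarithm of the number of balls, whenever $T_0\le T\le4^n/n$. The two complexity bounds meet at $T=4^n$. Li's theorem also covers $T<T_0$ and has a smaller failure probability. The tangent vectors $P_j$, control of their Gram matrix, and the alternation of mixing and active gates all appear in [7].

Li, Han, Li, Li and Liu [9] construct designs of optimal size and deduce that their circuits with $T=2^{\alpha n}$ gates, $0<\alpha<2$, have complexity $\Theta(T)$. They correlate the gates in order to exclude rare, weakly entangling circuits, which can dominate high moments when the gates are independent. Mutual information is insensitive to such rare events, and this lets us keep the standard ensembles.

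The information-theoretic tools are classical. We use the relation between mutual information and estimation error [11, 12], and entropy submodularity in the form due to Kaimanovich and Vershik [13]. Counting entropy scale by scale is in the spirit of Hochman [14], and averaging over a continuous family of subspaces is in the spirit of Marstrand's projection theorem [15]. The new ingredient is Proposition 3.

## 3 Complexity growth in random circuits

Throughout this section $n$ is large and $T\ge T_0$. "Typically" means with probability at least $1-e^{-\sqrt{T_*}}$.

### 3.1 Growth and saturation

The circuit itself shows that $\mathcal C_F(X)\le T$. Rosenthal [10] proved that every $n$-qubit state can be prepared to error $0.01$ with $O(2^n/n)$ gates from a finite gate set, using ancillas. Together with Theorem 1, these upper bounds give the following.

**Corollary 1.** *Fix $0<F\le0.9$. Typically,*
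$$\mathcal C_F(U_T|0^n\rangle)=\Theta\big(\min\{T,2^n/n\}\big).$$
*For any fixed $F\in(0,1)$ and $T\le4^n/n$, typically $\mathcal C_F(U_T)=\Theta(T)$.*

For states, this determines the slope, the saturation time and the height of the plateau up to constants.

### 3.2 Finite gate sets and distant elements

**Corollary 2.** *Fix a finite set $\mathsf G$ of two-qubit gates and $\delta\in(0,1)$. Typically, an ancilla-free $\mathsf G$-circuit that approximates $X$ within trace or diamond distance $\delta$ has $\Omega(T_*\log T_*/\log n)$ gates.*

*Proof.* There are at most $(n^2|\mathsf G|+1)^r$ circuits of size at most $r$. An approximating circuit has squared overlap at least $1-\delta^2$ with $X$. Apply Theorem 2. ∎

This bounds the complexity of [1, Appendix B]. It is superlinear in $T_*$ when $T$ is superpolynomial in $n$.

**Corollary 3.** *Fix $\varepsilon,F\in(0,1)$. The ensemble contains $\exp(\Omega(T_*\log T_*))$ outputs of complexity $\mathcal C_F=\Omega(T_*)$ whose pairwise overlaps are smaller than $\varepsilon$ in modulus.*

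*Proof.* Take a maximal family with this overlap property among the outputs of complexity at least $c_FT_*$. Every such output has overlap at least $\varepsilon$ with a member of the family. These outputs have probability at least $1/2$, so Theorem 2 bounds the size of the family from below. ∎

### 3.3 Scope

Our results concern the cost of producing a state or unitary. They do not give a linear bound for the strong complexity of [1], which is defined through distinguishing measurements. The proof varies gates continuously, so it does not cover random circuits drawn from a finite gate set. We also do not determine the height of the plateau for unitaries.

## 4 Proof of the main results

We use Propositions 3 and 4 and the elementary facts of Section 5.1. All of them are established in Section 5.

### 4.1 Proof of Theorem 1

Let $r=\lfloor c_FT_*\rfloor$. A circuit with at most $r$ gates involves at most $n+2r$ qubits. Replace each gate by an element of an $F/(4r)$-net of $U(4)$ in operator norm, which has at most $(Cr/F)^{16}$ elements. The fidelity changes by at most $F/2$. Hence $\mathcal C_F(X)\le r$ implies $(X|\rho X)\ge F/2$ for one of at most $\exp\big(Cr\log((n+r)/F)\big)$ density operators $\rho$.

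Fix an eigenbasis of each $\rho$. Let $\mathcal V$ consist of the eigenvectors with eigenvalue at least $F/4$, of which there are at most $4/F$ for each $\rho$. The other eigenvectors contribute at most $F/4$ to $(X|\rho X)$. So some $v\in\mathcal V$ has $|(v|X)|^2\ge F/4$.

Since $n\le T_*$, we have $\log|\mathcal V|\le Cc_FT_*\log T_*$ for large $n$. For small enough $c_F$, Theorem 2 applies with $\varepsilon=\sqrt F/2$. ∎

### 4.2 Proof of Theorem 2

**Parameters.** Put $f=\varepsilon^2/4$, take $\gamma$ from Proposition 3, and let $\bar s=\lceil1/\gamma\rceil$. Define
$$k_s=4^s a\,T_*\log T_*\quad(0\le s\le\bar s),\qquad 4^{\bar s}a=\tfrac{\gamma}{2}\min\{1,c_1\},\qquad c_\varepsilon=fa/4 .$$
Since $T_*\log T_*\le2D$, we have $k_{\bar s}\le\gamma D$. For large $n$, every $k_s$ lies in $[T_*,T_*^2]$.

Fix all gates that precede the factors in Proposition 4. Call their output $X_0$, and put $X_j=V_jX_{j-1}$. Suppose that the event $E=\{\max_v|(v|X_N)|\ge\varepsilon\}$ has probability greater than $e^{-\sqrt{T_*}}$. It suffices to derive a contradiction.

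**Conditioning costs little.** From now on, the $V_j$ and $X_j$ have their law conditioned on $E$. Let $V_j^*$ be an independent copy of the unconditioned factor. Let $\vartheta_j$ be the relative entropy of $(V_j,X_{j-1})$ with respect to $(V_j^*,X_{j-1})$. The chain rule and data processing give
$$\sum_j\vartheta_j\le\log\frac1{\Pr[E]}\le\sqrt{T_*}.$$

Put $g_j(k)=I_k(V_j^*X_{j-1})-I_k(X_{j-1})$, which is nonnegative by Lemma 5(b). By Lemma 5(d), for $k\in[T_*,T_*^2]$,
$$I_k(X_j)-I_k(X_{j-1})\ge g_j(k)-e_j,\qquad e_j=\vartheta_j+CT_*^{1/5}\sqrt{\vartheta_j}\,\log T_*+C. \tag{1}$$
Cauchy–Schwarz gives $\sum_j\sqrt{\vartheta_j}\le T_*^{3/4}$, so $\sum_je_j\le CT_*$.

**The output is partly recoverable at all times.** Choose a vector $v\in\{\pm1,\pm i\}\mathcal V$, as a function of $X_N$, with $\langle v,X_N\rangle\ge\varepsilon/\sqrt2$. Then $|\mathbb E[X_N\mid v]|^2\ge2f$. Applying the upper bound in (3) conditionally on $v$ gives
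$$I_{k_0}(X_N)\le\log(4|\mathcal V|)+\tfrac{k_0}2(1-2f).$$
We have $\log|\mathcal V|\le fk_0/4$ and $T_*=o(k_0)$. Thus (1) yields $I_{k_0}(X_j)\le\frac{k_0}2(1-f)$ for every $j$. The lower bound in (3) now shows that $q_{k_0}(X_j)\ge f$ for every $j$.

**Too much information is produced.** Suppose that the $j$th factor is a cell. The function $k\mapsto q_k(X_{j-1})$ is nondecreasing and takes values in $[0,1]$. Hence $q_{k_s}-q_{k_{s-1}}\le\gamma$ for some $s\in\{1,\dots,\bar s\}$. Proposition 3 gives
$$\sum_{s=1}^{\bar s}g_j(k_s)\ge\gamma L_j\log T_*,$$
where $L_j$ is the size of the cell. Summing (1) over $j$ and $s$, we find
$$\gamma c_1T_*\log T_*-C\bar s\,T_*\le\sum_{s=1}^{\bar s}I_{k_s}(X_N)\le\sum_{s=1}^{\bar s}\frac{k_s}2\le\frac{\gamma c_1}2T_*\log T_* .$$
This is false for large $n$. ∎

## 5 Technical background and contributions

### 5.1 The Gaussian channel

Let $m_k(y)$ and $\Sigma_k(y)$ be the mean and covariance of $X$ given $Y=y$. The density of $Y$ relative to the law of $Z$ is $e^{\psi}$, where
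$$\psi(y)=\log\mathbb E\,e^{\sqrt k\langle y,X\rangle-k/2},\qquad\nabla\psi=\sqrt k\,m_k,\qquad\nabla m_k=\sqrt k\,\Sigma_k .$$
We use the standard derivative formulas [11, 12], which for unit vectors read
$$\frac{dI_k}{dk}=\frac{1-q_k}2,\qquad\frac{dq_k}{dk}=\mathbb E\|\Sigma_k(Y)\|_F^2 . \tag{2}$$
In particular $q_k$ is nondecreasing, and
$$\tfrac k2(1-q_k)\le I_k(X)\le\tfrac k2\big(1-|\mathbb EX|^2\big). \tag{3}$$

If $W$ is a random unitary and $Z$ is independent of $(W,X)$, then $WZ$ is again a standard Gaussian independent of $(W,X)$. We may therefore use $WY$ as the channel output for the input $WX$.

**Lemma 5.**

(a) *For any coupling of $X,X'\in\mathcal X$, we have $|I_k(X)-I_k(X')|\le k\,\mathbb E|X-X'|$.*

(b) *$I_k(WX)-I_k(X)=I(W;WY)-I(W;Y)$. The last term vanishes if $W$ is independent of $X$. In the mutual informations, $W$ may be replaced by a parameter that determines it.*

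(c) *Let $(M,Y)$ and $(M',Y')$ have total variation distance $\lambda$, where $M$ and $M'$ lie in a set of size $e^b$. Then $|I(M;Y)-I(M';Y')|\le2\lambda b+2$.*

(d) *Let $W$ and $W^*$ be random products of at most $b$ two-qubit gates, where $n,b\le k$ and $W^*$ is independent of $X$. Let $\vartheta$ be the relative entropy of $(W,X)$ with respect to $(W^*,X)$. Then*
$$I_k(WX)\ge I_k(W^*X)-\vartheta-Cb\sqrt\vartheta\,\log k-C .$$

*Proof.* (a) We have $k/2-I_k(X)=\mathrm{KL}(Y\|Z)=\mathbb E\psi(Y)$. For $Y'=\sqrt kX'+Z$, nonnegativity of $\mathrm{KL}(Y'\|Y)$ gives $\mathrm{KL}(Y'\|Z)\ge\mathbb E\psi(Y')$. Use that $\psi$ is $\sqrt k$-Lipschitz, and then exchange $X$ and $X'$.

(b) By the chain rule, $I_k(WX)=I(W;WY)+I(X;Y\mid W)$ and $I_k(X)=I(W;Y)+I(X;Y\mid W)$.

(c) Couple the pairs so that they agree with probability $1-\lambda$. Let $h$ be the conditional entropy $H(M\mid Y)$ on the event of agreement. Both $H(M\mid Y)$ and $H(M'\mid Y')$ lie between $(1-\lambda)h$ and $(1-\lambda)h+\lambda b+\log2$. The same argument applies to $H(M)$ and $H(M')$.

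(d) Round $W$ and $W^*$, by the same map, to a $1/k$-net with $\exp(Cb\log k)$ elements. By (a), this costs at most $2$. Apply (b) to both rounded variables. The term $I(W;Y)$ is at most $I(W;X)\le\vartheta$. The remaining terms differ by at most $Cb\sqrt\vartheta\log k+2$, by Pinsker's inequality and (c). ∎

### 5.2 Small Gaussian rotations

Fix the law of $X$ and a large $k$. Equip the skew-Hermitian matrices with the inner product $\tau(A^\dagger B)$. For a covariance $\Gamma$ on this space, let $\Xi_\Gamma$ be a centered Gaussian element independent of $X$. Thus $\Xi_\Gamma=\sum_at_aM_a$ with $t$ standard Gaussian when $\Gamma=\sum_aM_a\otimes M_a$. Define the *gain*
$$G(\Gamma)=I_k(e^{\Xi_\Gamma}X)-I_k(X)\ge0 .$$

Call $\Gamma$ *small* if its rank is at most $k^{1/8}$ and $\mathbb E\|\Xi_\Gamma\|^2\le k^{-2/3}$. This holds if the sum above has at most $k^{1/8}$ terms and $\sum_a\|M_a\|\le k^{-1/3}$. By Jensen's inequality, a covariance dominated by a small one is small. Small rotations nearly commute, so they obey the entropy inequalities for sums of independent variables.

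**Lemma 6.** *Suppose that $\Gamma_1+\Gamma_2+\Gamma_3$ is small. Then:*

(i) $G(\Gamma_1)\le G(\Gamma_1+\Gamma_2)+C$.

(ii) $G(\Gamma_1+\Gamma_2+\Gamma_3)-G(\Gamma_1+\Gamma_2)\le G(\Gamma_1+\Gamma_3)-G(\Gamma_1)+C$.

(iii) $G(\Gamma_1)\le C\,\mathrm{rank}(\Gamma_1)\log k$.

*Moreover, for $\Gamma=\sum_{a=1}^rM_a\otimes M_a$:*

(iv) $G(\Gamma)\le\frac k2\sum_a\|M_a\|^2$.

(v) *If $r\le k^{1/8}$ and $\sum_a\|M_a\|\le k^{-1/3}$, then $I_k(e^{t_rM_r}\cdots e^{t_1M_1}X)-I_k(X)\ge G(\Gamma)-C$.*

*Proof.* For (iv), put $W=e^{\Xi_\Gamma}$. By Lemma 5(b) and convexity of relative entropy,
$$G(\Gamma)=I(t;WY)\le\mathbb E_t\,\mathrm{KL}(WY\|Y)\le\tfrac k2\mathbb E|WX-X|^2\le\tfrac k2\mathbb E|\Xi_\Gamma X|^2\le\tfrac k2\sum_a\|M_a\|^2 .$$

For (i)–(iii), write each $\Gamma_i$ as a sum of $\mathrm{rank}(\Gamma_i)$ terms $M_a\otimes M_a$. Since $M_a=\mathbb E[t_a\Xi_{\Gamma_i}]$, we have $\|M_a\|\le k^{-1/3}$. So in these cases, and in (v), there are $r\le3k^{1/8}$ coordinates, each with $\|M_a\|\le k^{-1/3}$.

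An *arrangement* $W(t)$ is obtained by splitting $\sum_at_aM_a$ into groups and multiplying their exponentials in some order. Obtain $\hat t$ by rounding each coordinate to a multiple of $1/k$, and setting it to zero if its modulus exceeds $k$. Then $\hat t$ takes $\exp(Cr\log k)$ values and $\mathbb E\|W(t)-W(\hat t)\|\le1/k$. By Lemma 5(a,b),
$$I_k(W(t)X)-I_k(X)=I(\hat t;W(\hat t)Y)+O(1).$$
This proves (iii).

Skew-Hermitian matrices satisfy $\|\prod_ie^{N_i}-e^{\sum_iN_i}\|\le(\sum_i\|N_i\|)^2$. Hence $\mathbb E\|W(\hat t)-W'(\hat t)\|\le Ck^{-2/3}$ for any two arrangements built from the groups $\Xi_{\Gamma_i}$, and for any two arrangements in (v). Unit Gaussians whose means are at distance $x$ have total variation distance at most $x/2$. The pairs $(\hat t,W(\hat t)Y)$ and $(\hat t,W'(\hat t)Y)$ are therefore within distance $Ck^{-1/6}$.

By Lemma 5(c), rearranging changes the information that the output carries about any subset of the coordinates of $\hat t$ by at most $Ck^{-1/6}r\log k+2=O(1)$. This proves (v).

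Let $W_i$ be the rounded version of $e^{\Xi_{\Gamma_i}}$, with coordinates $\hat t_i$. Part (i) follows from $I_k(W_2W_1X)\ge I_k(W_1X)$. Up to $O(1)$, the left side of (ii) equals $I(\hat t_3;W_3W_2W_1Y)$, and hence $I(\hat t_3;W_2W_3W_1Y)$. By data processing this is at most $I(\hat t_3;W_3W_1Y)$, which equals $G(\Gamma_1+\Gamma_3)-G(\Gamma_1)+O(1)$. ∎

### 5.3 The gain at the finest scale

**Lemma 7.** *Consider a cell at a large level $k\le D$, independent of $X$, and put $\Delta=\sum_aA_a\otimes A_a$. With $q_\kappa=q_\kappa(X)$ and the expectation taken over the cell,*
$$\mathbb E\,G(\Delta/k)\ge c\,p\,q_{k/4}-Cp\big(q_k-q_{k/4}+k/D\big)-C .$$

*Proof.* **Truncation and notation.** Let $\Lambda=2C_0/c_0$, and let $\Pi$ be the spectral projector of $\Theta$ for $[0,\Lambda]$. Put $\bar A_a=\sum_b\Pi_{ab}A_b$. Since $\|A_b\|\le1$, we have $\|\bar A_a\|\le\sqrt p$. Every nonnegative quadratic form $\mathcal Q$ satisfies
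$$\sum_a\mathcal Q(\bar A_a)\le\sum_a\mathcal Q(A_a). \tag{4}$$
By (C3),
$$\mathbb E\sum_a\|\bar A_a\|_2^2\ge\mathbb E\big[\mathrm{tr}\,\Theta-\Lambda^{-1}\mathrm{tr}\,\Theta^2\big]\ge c_0p/2. \tag{5}$$

Let $t\in\mathbb R^p$ be standard Gaussian, $\Xi=k^{-1/2}\sum_at_a\bar A_a$ and $W=e^\Xi$. Note that $\|\Xi\|\le\sqrt{p/k}\,|t|$. The matrices $S\bar A_aS^\dagger$ and $SWS^\dagger$ lie in $\mathfrak A$. They are functions of $t$ and $(SA_aS^\dagger)_a$, so they are jointly independent of $S$.

For $\kappa\le k$, set $Y=\sqrt\kappa X+Z$, $X'=WX$ and $Y'=WY$. Informations and conditional expectations are computed with the cell fixed, while $\mathbb E$ also averages over the cell. Define
$$m=\mathbb E[X'\mid Y',t]=Wm_\kappa(Y),\qquad u=\mathbb E[X'\mid Y'],\qquad\delta=m-u .$$
Let $\Sigma$ and $\Sigma'$ be the covariances of $X'$ given $(Y',t)$ and given $Y'$. Put $\tilde q_\kappa=\mathbb E|u|^2$ and $g(\kappa)=\mathbb E\,I(t;Y')$. With dots denoting derivatives in $\kappa$, equation (2) and Lemma 5(b) give
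$$2\dot g=q_\kappa-\tilde q_\kappa=\mathbb E|\delta|^2,\qquad\dot q=\mathbb E\|\Sigma\|_F^2,\qquad\dot{\tilde q}=\mathbb E\|\Sigma'\|_F^2. \tag{6}$$
By (4) and Lemma 6(i), $\mathbb EG(\Delta/k)\ge g(k)-C$. It remains to bound $g(k)$ from below.

**Step 1: estimating $t$.** The relative entropy of a law with respect to the standard Gaussian is at least half the squared norm of its mean. Therefore
$$g(\kappa)\ge\tfrac12\sum_a\mathbb E\big(\mathbb E[t_a\mid Y']\big)^2 .$$

We have $\partial_{t_a}W=k^{-1/2}\tilde A_aW$, where $\tilde A_a=\int_0^1e^{s\Xi}\bar A_ae^{-s\Xi}\,ds$ and $\|\tilde A_a-\bar A_a\|\le\sqrt p\,\|\Xi\|$. The density of $(t,Y')$ relative to the standard Gaussian is $e^{\psi(W^{-1}y)}$. Gaussian integration by parts in $t_a$ gives
$$\mathbb E[t_a\mid Y']=\sqrt{\kappa/k}\;\mathbb E\big[\langle\tilde A_am,Y'\rangle\mid Y'\big].$$

For a skew-Hermitian $M=M(t)$, the variable $\langle Mm,Y'\rangle$ is the conditional expectation of $\langle MX',Y'\rangle=\langle MX',WZ\rangle$ given $(Y',t)$. Its second moment is thus at most $\mathbb E\|M\|^2$. For $M=\tilde A_a-\bar A_a$, this is at most $p^3/k$. It follows that
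$$g(\kappa)\ge\frac{\kappa}{4k}\sum_a\mathbb E\langle\bar A_au,Y'\rangle^2-1. \tag{7}$$

**Step 2: an identity.** Let $e^{-\phi}$ be the Lebesgue density of $Y'$. Then $\nabla\phi=y-\sqrt\kappa\,u$ and $\nabla^2\phi=\mathbb 1-\kappa\Sigma'$. For a smooth bounded vector field $v$ with bounded derivatives, two integrations by parts give
$$\mathbb E\big(\langle v,\nabla\phi\rangle-\mathrm{div}\,v\big)^2=\mathbb E\langle v,\nabla^2\phi\,v\rangle+\mathbb E\,\mathrm{tr}\big[(\nabla v)^2\big].$$
Take $v=Mu$ with $M$ skew-Hermitian, viewed as an antisymmetric operator on $\mathcal H$. Then $\langle Mu,u\rangle=0$ and $\mathrm{div}\,v=\sqrt\kappa\,\mathrm{tr}(M\Sigma')=0$. Hence
$$\mathbb E\langle Mu,Y'\rangle^2=\mathbb E|Mu|^2-\kappa\,\mathbb E\langle Mu,X'\rangle^2-\kappa\,\mathbb E\,\mathrm{tr}(\Sigma'M\Sigma'M^{\mathsf T}). \tag{8}$$
We sum this over $M=\bar A_a$ and bound the three terms.

**Step 3: the first and last terms.** We have $|\bar A_au|^2\ge\frac12|\bar A_am|^2-|\bar A_a\delta|^2$, and $\sum_a|\bar A_a\delta|^2\le p|\delta|^2$ by (4). The traceless part of $W^\dagger\bar A_a^\dagger\bar A_aW$ has norm at most $p$. Applying (C4) to it shows that
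$$\mathbb E|\bar A_am|^2\ge q_\kappa\,\mathbb E\|\bar A_a\|_2^2-Cp/\sqrt k .$$
With (5) and (6), we obtain
$$\sum_a\mathbb E|\bar A_au|^2\ge\tfrac{c_0}4\,p\,q_\kappa-2p\dot g-C. \tag{9}$$

The trace in (8) is a nonnegative quadratic form in $M$, bounded by $\|M\|^2\|\Sigma'\|_F^2$. By (4) and (6),
$$\sum_a\mathbb E\,\mathrm{tr}(\Sigma'\bar A_a\Sigma'\bar A_a^{\mathsf T})\le p\,\dot{\tilde q}. \tag{10}$$

**Step 4: the middle term.** Decompose
$$\langle\bar A_au,X'\rangle=\langle\bar A_am,X'\rangle-\langle\bar A_a\delta,m\rangle-\langle\bar A_a\delta,X'-m\rangle .$$
For the first piece, use (4) and apply (C4) to $W^\dagger A_aW$ and the vectors $m_\kappa(Y)$ and $X$. This gives
$$\sum_a\mathbb E\langle\bar A_am,X'\rangle^2\le Cp\,(D^{-1}+k^{-2}).$$

For the other two pieces, define the seminorm $\beta(x)=\sup_{|z|=1}|\sum_az_a\bar A_ax|$, where $z\in\mathbb R^p$. It satisfies $\beta(x)\le\sqrt p\,|x|$. Antisymmetry gives
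$$\sum_a\langle\bar A_a\delta,m\rangle^2\le\beta(m)^2|\delta|^2 .$$
The positive operator $K=\sum_a(\bar A_a\delta)(\bar A_a\delta)^{\mathsf T}$ has norm $\beta(\delta)^2$ and trace at most $p|\delta|^2$. Thus $\|K\|_F\le\sqrt p\,\beta(\delta)|\delta|$, and
$$\sum_a\mathbb E\big[\langle\bar A_a\delta,X'-m\rangle^2\mid Y',t\big]=\mathrm{tr}(\Sigma K)\le p\|\Sigma\|_F^2+\beta(\delta)^2|\delta|^2 .$$

We next bound $\beta$. Let $e$ be the Frobenius norm of the matrix $\big(\langle A_aX,A_bX\rangle-\Theta_{ab}\big)_{ab}$. The fourth-moment bound in (C4), applied to the traceless part of $A_a^\dagger A_b$, gives $\mathbb Ee^4\le Cp^4/k^2$. Since $\beta(X)^2\le\Lambda+e$,
$$\beta(X')\le\sqrt{\Lambda+e}+\sqrt p\,\|\Xi\|\le\sqrt\Lambda+2+\zeta,\qquad\zeta=e^2+p\|\Xi\|^2 .$$
Here $\mathbb E\zeta^2\le Cp^6/k^2\le C/k$. By convexity, $\beta(m)$ and $\beta(u)$ obey the same bound with $\zeta$ replaced by its conditional expectations. Also $\beta(\delta)\le\beta(m)+\beta(u)$ and $|\delta|\le2$. Therefore
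$$\mathbb E\big[(\beta(m)^2+\beta(\delta)^2)|\delta|^2\big]\le C\big(\mathbb E|\delta|^2+1/k\big).$$
Collecting the three pieces,
$$\sum_a\mathbb E\langle\bar A_au,X'\rangle^2\le C\big(p/D+p\dot q+\dot g+1/k\big). \tag{11}$$

**Step 5: averaging over $\kappa$.** The functions $g$, $q$ and $\tilde q$ are nondecreasing by (6). For $\kappa\in[k/2,k]$, equations (7)–(11) give
$$8g(k)\ge\tfrac{c_0}4\,p\,q_{k/4}-Ck\dot g-Cpk(\dot q+\dot{\tilde q})-Cpk/D-C .$$
Average over this interval. The average of $k\dot g$ is at most $2g(k)$, and that of $k\dot q$ is at most $2(q_k-q_{k/4})$.

The average of $k\dot{\tilde q}$ is $2(\tilde q_k-\tilde q_{k/2})$. We have $\tilde q_k\le q_k$. Averaging $\tilde q=q-2\dot g$ over $[k/4,k/2]$ gives $\tilde q_{k/2}\ge q_{k/4}-8g(k)/k$. Since $p\le k$, we conclude that
$$Cg(k)\ge\tfrac{c_0}4\,p\,q_{k/4}-Cp\big(q_k-q_{k/4}+k/D\big)-C .\qquad∎$$

### 5.4 From one scale to many: proof of Proposition 3

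Take $\gamma$ small and $k_f$ large in terms of $f$. Lemma 7 then gives
$$\mathbb E\,G(\Delta/k)\ge c_f\,\ell L,\qquad c_f=cf .$$
Put $\Gamma=\sum_j(iP_j)\otimes(iP_j)$ and $\bar G(\eta)=\mathbb E\,G(\eta^2\Gamma)$. Let $M=\max\{2,4/\sqrt{c_f}\}$. We claim that
$$\bar G(\eta)-\bar G(\eta/M)\ge c_fL/4\qquad\text{for all }\eta\in[k^{-1/2},k^{-2/5}]. \tag{12}$$

We compare $2\ell$ slightly tilted copies of the span of the $P_j$. At amplitude $\eta$, their differences reach the scale $k^{-1/2}$, where Lemma 7 detects them. At amplitude $\eta/M$, the copies are almost indistinguishable.

**Tilted copies.** Choose $\alpha\in(0,\pi/8]$ with $2\eta^2\sin^2 2\alpha=1/k$. Then $k\eta^2\alpha^2\le1/2$. For $\nu=(\mu,\pm)$, set
$$P_j^\nu=e^{\mp i\alpha B_\mu}P_je^{\pm i\alpha B_\mu},\qquad\Gamma_\nu=\sum_j(iP_j^\nu)\otimes(iP_j^\nu).$$
By (C2), each $\Gamma_\nu$ has the law of $\Gamma$. Write $\eta'=\eta/M$. Every covariance to which we apply Lemma 6 is small, because it is dominated by one with at most $3p$ terms whose norms sum to at most $Cp\eta\le k^{-1/3}$.

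**The large amplitude.** Since $B_\mu^2=\mathbb 1$,
$$iP_j^{\mu,+}-iP_j^{\mu,-}=2\sin(2\alpha)\,A_{(\mu,j)} .$$
The inequality $(x\pm y)\otimes(x\pm y)\preceq2x\otimes x+2y\otimes y$ then gives $\Delta/k\preceq\eta^2\sum_\nu\Gamma_\nu$. Apply Lemma 6(i). Then lower the amplitudes from $\eta$ to $\eta'$ one at a time, using Lemma 6(ii). This gives
$$G(\Delta/k)\le G\Big(\eta'^2\sum_\nu\Gamma_\nu\Big)+\sum_\nu\big[G(\eta^2\Gamma_\nu)-G(\eta'^2\Gamma_\nu)\big]+C\ell. \tag{13}$$

**The small amplitude.** Let $\Omega_\nu$ be the covariance built from the differences $i(P_j^\nu-P_j)$, each of which has norm at most $2\alpha$. Then $\sum_\nu\Gamma_\nu\preceq4\ell\,\Gamma+2\sum_\nu\Omega_\nu$. Lemma 6(i)–(iv), with $\Gamma_1=0$ in (ii), yields
$$G\Big(\eta'^2\sum_\nu\Gamma_\nu\Big)\le G(4\ell\eta'^2\Gamma)+G\Big(2\eta'^2\sum_\nu\Omega_\nu\Big)+C\le CL\log k+\frac{4\ell L}{M^2}. \tag{14}$$

Insert (14) into (13), take expectations and divide by $\ell L$:
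$$c_f\le\frac2L\big[\bar G(\eta)-\bar G(\eta')\big]+\frac4{M^2}+\frac{C\log k}\ell+\frac CL .$$
The term $4/M^2$ is at most $c_f/4$. Since $L\ge\ell\ge(\log k)^{3/2}$, the last two terms sum to at most $c_f/4$ for large $k$. This proves (12).

**Summing the scales.** Let $\eta_0=k^{-2/5}$. Sum (12) over those $\eta=\eta_0,\eta_0/M,\dots$ that are at least $k^{-1/2}$. As $\bar G\ge0$,
$$\bar G(\eta_0)\ge\frac{c_fL\log k}{40\log M}.$$

By (C1), $VX$ has the law of $Ve^{i\eta_0t_LP_L}\cdots e^{i\eta_0t_1P_1}X$, where $t$ is an independent standard Gaussian. The functional $I_k$ is concave in the input law and invariant under fixed unitaries. Conditioning on the cell and using Lemma 6(v), we obtain
$$I_k(VX)\ge I_k(X)+\bar G(\eta_0)-C .$$
Decreasing $\gamma$ and increasing $k_f$ completes the proof. ∎

### 5.5 Cells in random circuits: proof of Proposition 4

The only result about random circuits that we import is the following.

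**Fact** (Baer and Haah [6]). *For every finite-dimensional unitary representation $\pi$ of $SU(2^n)$, the norm $\|\mathbb E\,\pi(R)-\mathbb E_{\rm Haar}\,\pi\|$ is at most $1-c$ when $R$ consists of two brickwork layers. It is at most $1-c/n$ when $R$ is one gate of either sequential model.*

For the sequential line, this follows from the brickwork bound and the converse detectability lemma, as stated in [6]. We need only $\pi(R)=R^{\otimes s}\otimes\bar R^{\otimes s}$ with $s=2,4$, so the phases of the gates play no role.

#### Moment estimates

Say that $R$ has *length* $m$ if it consists of $m$ brickwork layers or $mn$ sequential gates. Its second and fourth moment operators are then within $Ce^{-cm}$ of the Haar ones. The adjoint representation is irreducible, so for traceless $O$ and arbitrary $O'$,
$$\mathbb E|\tau(O'R^\dagger OR)|^2\le\omega_m\|O\|_2^2\|O'\|_2^2,\qquad\omega_m=2d^{-2}+Ce^{-cm}. \tag{15}$$
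The same holds with $R$ and $R^\dagger$ exchanged. This gives the moment bounds of (C4) in two cases.

- *Unitaries, when $S$ has length $m$ with $e^{-cm}\le k^{-2}$.* Take $O'=\xi\xi'^\dagger$ in (15). The fourth moment vanishes because $\tau(O)=0$.
- *States, when $S$ has length $m\ge C_1n$ for a large constant $C_1$.* Taking $O'=d\,\xi\xi'^\dagger$ gives $d\omega_m\le C/d$. The Haar fourth moment is at most $24/d^2$, since only permutations without fixed points contribute and each has at most two cycles. The deviation from it is at most $Cd^2e^{-cm}\le C/d^2$. Finally, $d\ge k$.

#### The common construction

For a site $x$ and a time $s$, call $R_s^\dagger\sigma^z_xR_s$ a *marked operator*, where $R_s$ is the evolution from the start of the cell to time $s$. All $P_j$ and $B_\mu$ will be marked operators, in the following order:

1. the initial stretch $S$;
2. the operators $B_1,\dots,B_\ell$, each followed by a buffer of length at least $\ell$;
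3. $L$ *active* gates, with $P_j$ marked just after the $j$th of them, on its lower-numbered site.

A rotation $e^{i\alpha\sigma^z_x}$ inserted at a marked location can be absorbed into the preceding Haar gate on that site. This gives (C1) and (C2). The independence required in (C4) is immediate.

For the upper bound in (C3), consider the blocks of $\Theta$ indexed by $(\mu,\mu')$. The map $P\mapsto\frac12[B_\mu,P]$ is a contraction for $\|\cdot\|_2$. Each diagonal block is therefore dominated by the Gram matrix of the $P_j$. For $\mu<\mu'$,
$$\tau\big(A_{(\mu,j)}^\dagger A_{(\mu',j')}\big)=-\tfrac12\tau\big(B_\mu[P_j,A_{(\mu',j')}]\big).$$
Evolve all operators to the end of the buffer that follows $B_\mu$. Then $B_\mu$ is conjugated by that buffer, while the other operators are independent of it. By (15), the entry has second moment at most $\omega_\ell$. In both constructions below, $\omega_\ell\le C/k$. Hence
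$$\mathbb E\,\mathrm{tr}\,\Theta^2\le\ell\sum_{j,j'}\mathbb E\,\tau(P_jP_{j'})^2+Cp^2/k .$$
To establish (C3), it thus suffices to show that
$$\sum_{j,j'}\mathbb E\,\tau(P_jP_{j'})^2\le CL,\qquad\sum_j\mathbb E\|A_{(\mu,j)}\|_2^2\ge cL\quad\text{for each }\mu. \tag{16}$$

#### Sequential circuits

Take $\ell=n^2$ and $L=n^5$. Let $S$ and each buffer consist of $n^3$ gates. Precede each buffer by one further gate, and mark $B_\mu$ just after this gate, on its lower-numbered site. The cell has at most $3n^5$ gates. The parameter conditions hold because $n^{140}\le T_*\le k\le4^n$. By the moment estimates, (C4) holds with $\mathfrak A$ the full matrix algebra.

For $j<j'$, we have $\tau(P_jP_{j'})=\tau(OR^\dagger O'R)$ with independent $O$, $R$ and $O'$. Here $O$ is $\sigma^z$ on a site of gate $j$, the circuit $R$ consists of the gates strictly between $j$ and $j'$, and $O'$ is $\sigma^z$ conjugated by gate $j'$.

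Both $\mathbb E\,O\otimes O$ and $\mathbb E\,O'\otimes O'$ have the form $\sum_Qu_Q\,Q\otimes Q$, where $u$ is a probability distribution on nonidentity Pauli strings. A site lies on a random edge with probability at most $2/(n-1)$, so $\sum_Qu_Q^2\le2/(n-1)$. The Fact gives
$$\mathbb E\,\tau(P_jP_{j'})^2\le2d^{-2}+\frac Cn\,e^{-c(j'-j)/n}.$$
Summing proves the first bound in (16).

Next, $\|A_{(\mu,j)}\|_2^2=\frac12\big(1-\tau(B_\mu P_jB_\mu P_j)\big)$. If the buffer after $B_\mu$ were Haar distributed, the trace would have mean $-1/(d^2-1)$. The actual mean differs from this by at most $Cde^{-cn^2}$. Hence $\mathbb E\|A_{(\mu,j)}\|_2^2\ge1/4$, which is the second bound.

Cut the last $\lfloor T_*\rfloor$ gates into consecutive cells, and let each leftover gate be its own factor. This proves Proposition 4 for the sequential models.

#### Brickwork circuits

Put $\ell=\lceil(\log T_*)^2\rceil$, $h=\ell^2$ and $w=\min\{n,h\}$. A *slab* consists of $4h$ consecutive layers. Given an interval $J$ of $w$ sites, let $V$ be the product of the gates of a slab in the backward light cone of $J$. It has at most $36h^2$ gates.

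The active gates are those inside $J$ in the last $h$ layers, so $hw/4\le L\le hw$. The parameter conditions hold for large $n$. We compute marked operators in a full slab, obtained by completing $V$ with independent Haar gates. This does not change the $P_j$.

Let $S$ be the first $h$ layers. Mark $B_\mu$ after layer $h+\mu\ell$, at a site $x_\mu$ within distance $3h$ of $J$ that is chosen below. Let $\mathfrak A$ consist of the operators supported within distance $4h$ of $J$.

*First bound in (16).* Distinct $P_j$ from the same layer are orthogonal. If their layers differ by $m\ge1$, they are orthogonal unless their sites are within distance $m$, and then (15) applies. So for each $j$,
$$\sum_{j'}\mathbb E\,\tau(P_jP_{j'})^2\le1+2L/d^2+C\sum_{m\ge1}(2m+1)e^{-cm}\le C .$$

*Operator spreading.* Let $R$ have at least $h$ layers. Let $O$ be traceless with $\|O\|_2\le1$, and suppose that $R^\dagger OR$ is supported in a fixed set of at most $11w$ sites. For a Pauli string $Q$ of weight $|Q|$, put $\varpi(Q)=\mathbb E|\tau(QR^\dagger OR)|^2$.

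The law of $R$ is invariant under single-qubit unitaries. Hence distinct Pauli coefficients of $R^\dagger OR$ are uncorrelated, and $\varpi(Q)$ depends only on the support of $Q$. By (15), $\varpi(Q)\le Ce^{-cw}$. At most $(33e/\theta)^{\theta w}$ strings on $11w$ sites have weight at most $\theta w$. For a small absolute constant $\theta>0$, it follows that
$$\sum_{|Q|\le\theta w}\varpi(Q)\le Ce^{-cw}. \tag{17}$$

*Second bound in (16).* At the time of $B_\mu$, the operator $P_j$ has the form $R^\dagger\sigma^z_yR$, where $R$ has between $h$ and $3h$ layers. It is supported on the at most $7w$ sites within distance $3h$ of $J$. Summing over these sites and using (17),
$$\sum_x\mathbb E\big\|\tfrac12[\sigma_x^z,R^\dagger\sigma_y^zR]\big\|_2^2=\tfrac23\sum_Q\varpi(Q)|Q|\ge\theta w/3 .$$
Sum over $j$ and let $x_\mu$ be the best site. This gives the bound with constant $\theta/21$.

*Property (C4).* The moment estimates cover unitaries, and they cover states when $h\ge C_1n$. In the remaining case $w\ge h/C_1$. For a set $K$ of sites,
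$$\sum_{\mathrm{supp}\,Q\subseteq K}|(\xi'|Q\xi)|^2=2^{|K|}\,\big\|\mathrm{tr}_{K^c}\,\xi\xi'^\dagger\big\|_F^2\le2^{|K|}.$$
There are $3^{|K|}$ strings with support exactly $K$. Applying (17) with $R=S$, we get
$$\mathbb E|(\xi'|S^\dagger OS\xi)|^2\le\sum_Q\varpi(Q)(2/3)^{|Q|}\le Ce^{-cw}\le k^{-2}.$$
Since $\|O\|\le1$, the fourth moment is no larger.

*Packing.* In each slab, choose at least $n/(20w)$ intervals $J$ at mutual distances greater than $8h$. Their backward light cones act on disjoint sites, and each contains all predecessors of its gates. The slab can therefore be executed by applying these cells first and the remaining gates one at a time afterwards.

The sizes of the cells in one slab sum to at least $nh/80$. Because $T_*\ge n(\log n)^5$, the last $\lfloor T_*\rfloor$ gates contain at least $cT_*/(nh)$ complete slabs. Let every gate outside a cell be its own factor. This completes the proof of Proposition 4. ∎
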